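\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\bu}{\mathbf u}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\db}{\overline\partial}
\newcommand{\we}{\wedge}
\newcommand{\eps}{\varepsilon}
\newcommand{\git}{/\!\!/}
\newcommand{\an}{/\!\!/_{\!an}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
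\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Compact moduli of sheaves on K\"ahler manifolds]{Analytic GIT-Quotients and Compact Moduli of Sheaves on K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On an arbitrary compact K\"ahler manifold, the Gieseker-Maruyama semistable torsion-free sheaves with a given Chern character are shown to possess a moduli space that is a compact Hausdorff complex space. Its local models are analytic GIT-quotients, and its points correspond to polystable sheaves. The same construction equips the Buchdahl-Schumacher classifying space of polystable vector bundles with a possibly non-reduced structure and a universal property over all complex spaces. Compactness rests on a boundedness theorem for slope-semistable sheaves, which is proved in all dimensions.
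\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to compactify the moduli space of stable vector bundles on an arbitrary compact K\"ahler manifold as a complex space. We prove that the Gieseker-Maruyama semistable torsion-free sheaves with a given Chern character have a \emph{compact Hausdorff moduli space} (Theorem~\ref{th:main}). Its points are the isomorphism classes of polystable sheaves, its local models are analytic GIT-quotients, and it corepresents the functor of flat families. There is no restriction on the dimension, the rank or the K\"ahler class, and the manifold need not be algebraic.

Buchdahl and Schumacher \cite{bs1} glued analytic GIT-quotients of Kuranishi spaces to a reduced classifying space $\cM_{GIT}$ of slope-polystable vector bundles. In \cite{bs2} they obtained a coarse moduli space in the weakly normal category. These spaces are not compact in general. Our construction (Theorem~\ref{th:moduli}) applies to singular sheaves and to non-reduced parameter spaces, and it contains the existence of $\cM_{GIT}$ as a special case.

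On projective manifolds the moduli space of semistable sheaves is due to Gieseker, Maruyama and Simpson (cf.\ \cite{hl}). Irrational K\"ahler classes on such manifolds were treated by Greb and Toma \cite{gt}, and an algebraic counterpart of $\cM_{GIT}$ was given by Pavel and Toma \cite{pt1}. For general K\"ahler manifolds the survey \cite{pt2} lists as open both the existence of the Gieseker-Maruyama space and the boundedness of semistable sheaves. Toma \cite{t1,t2,t3} established analytic versions of Grothendieck's boundedness criterion and of Langton's theorem, and these are essential here. Recently Zhou \cite{zh} proved boundedness on K\"ahler \emph{surfaces}, by realizing Uhlenbeck limits in flat families through $L^2$-estimates; he also reports work in progress by Teleman and Toma on this case. We prove boundedness in \emph{every dimension} (Theorem~\ref{th:bounded}), by a different method.

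The local models are obtained from Kuranishi's method, applied to the superconnections of Block \cite{bl} and Bismut, Shen and Wei \cite{bsw}; see Wei \cite{wei} for their deformation theory. Small deformations of a polystable sheaf, and the homomorphisms between them, are described by representations of the Ext-quiver (Theorem~\ref{th:local}). For projective manifolds such a description was given by Toda \cite{to}, and for the bundle case compare \cite{bs0}. The gluing and the Hausdorff property follow from it.

For boundedness we consider a sequence of stable reflexive sheaves whose Hermite-Einstein connections converge outside a set $Z$ of real codimension four. The deformations of the limit on $X\setminus Z$ may form a space of infinite dimension, and they do not record where the curvature concentrates. We therefore add a $\db$-primitive of the second Chern character form to the data. Locally the sheaves are extended along a pencil of projective lines, as in Donaldson's description of instantons \cite{do}. The added primitive determines the power sums of the divisor of jumping lines, which serve as coordinates in the manner of Barlet \cite{ba}. As a result the data on a fixed compact subset of $X\setminus Z$ determine the data on every larger one \emph{holomorphically}. Douady's compact operator argument \cite{dou} then yields a parameter space of finite dimension.

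We do not decide whether the moduli space is K\"ahler, and sheaves of rank zero are not considered.

\section{Analytic GIT-quotients and bounded sets of sheaves}

Throughout, $(X,\omega)$ is a connected compact K\"ahler manifold of dimension $n$. Complex spaces need not be reduced. A \emph{family} over $T$ is a coherent sheaf on $X\times T$ that is flat over $T$.

\subsection{Quotients}\label{se:git}
Let a reductive group $G$ act linearly on a hermitian vector space $V$, with a maximal compact subgroup acting unitarily. Let $p:V\to V\git G$ be the quotient and $U$ an open ball around $0$. By the Kempf-Ness theorem $p(U)$ is open, and its preimage is $\wt U=G\cdot U$. Let $\wt S\subset\wt U$ be a closed $G$-invariant subspace. Then $p(\wt S)$, with the sheaf of invariant holomorphic functions, is a closed complex subspace of $p(U)$ and carries the quotient topology (\cite{ro,sn}, cf.\ \cite[\S2]{bs1}). This is the \emph{analytic GIT-quotient} $\wt S\an G$. An invariant morphism on a $p$-saturated open subset of $\wt S$ descends uniquely to the quotient.

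If $V$ is a space of representations of a quiver, the closed orbits are the semisimple representations, $p(v)$ is the semisimplification of $v$, and the non-simple points form a closed subvariety of $V\git G$ \cite{lp}.

\subsection{Bounded sets}
The Hilbert polynomial of a coherent sheaf is $\chi_E(m)=\int_X\ch(E)e^{m\omega}\td(X)$. Its coefficients are called the \emph{degrees} of $E$. A torsion-free sheaf $E$ is \emph{Gieseker-Maruyama semistable} if $\chi_F/\rk F\le\chi_E/\rk E$ for $m\gg0$ and all $0\ne F\subset E$. Slope-(semi)stability refers to $\mu(E)=c_1(E)\cdot\omega^{n-1}/\rk E$.

A set of sheaves is \emph{bounded} if its members occur among the fibers, over a compact subset of a complex space $S$, of one coherent sheaf on $X\times S$. Resolution of singularities, flattening and induction on $\dim S$ show that $S$ may be taken smooth and the sheaf flat. In particular only finitely many Chern characters occur. Dualizing commutes with restriction to general fibers, so the same induction shows that the double duals form a bounded set.

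\begin{theorem*}[Toma \cite{t1,t2,t3}]\strut
\begin{itemize}
\item[(T1)] Kernels and images of homomorphisms between members of bounded sets form bounded sets, and so do extensions.
\item[(T2)] A set of quotients of members of a bounded set is bounded if its degrees are bounded. For torsion-free quotients an upper bound for the slopes suffices.
\item[(T3)] For a family over $T$, the part of the relative Douady space of quotients on which the degrees obey given bounds is proper over $T$.
\item[(T4)] Both kinds of semistability are Zariski open in families.
\item[(T5)] Let $\cE$ be a family over a connected manifold $S$ with Gieseker-Maruyama semistable general fiber, and let $K\subset S$ be compact. There are a proper modification $S'\to S$ and a family over $S'$ that is semistable over the preimage of $K$ and agrees with the pull-back of $\cE$ over the semistable locus of $\cE$.
\end{itemize}
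\end{theorem*}

\subsection{Two classes of sheaves}
\begin{definition}
A class $\cK$ of torsion-free sheaves containing $0$ is a \emph{stability class} if the following holds.
\begin{itemize}
\item[(K1)] It is closed under kernels, cokernels and extensions.
\item[(K2)] Belonging to $\cK$ is an open condition in families.
\item[(K3)] Let $\cE$ be a family with fibers in $\cK$, and let $t_k\to t$. Every sequence of quotients $\cE_{t_k}\to Q_k\in\cK$ has a subsequence that converges in the relative Douady space to a quotient $\cE_t\to Q\in\cK$.
\end{itemize}
\end{definition}

Such a class is an abelian category of finite length. Its simple and semisimple objects are called \emph{stable} and \emph{polystable}, and $\gr E$ denotes the sum of the Jordan-H\"older factors of $E$.

\begin{proposition}\label{pr:classes}
The following are stability classes:
\begin{itemize}
\item[(i)] the class $\cK_q$ of Gieseker-Maruyama semistable sheaves with $\chi_E=\rk(E)\,q$, for a fixed polynomial $q$;
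\item[(ii)] the class $\cK_\mu$ of iterated extensions of slope-stable vector bundles of a fixed slope $\mu$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Property (K1) is standard, and (K2) is (T4). In (K3) a limit $Q$ exists by (T3). The kernel of $\cE_t\to Q$ has Hilbert polynomial proportional to $q$, so it lies in $\cK_q$, and hence $Q$ does.

(ii) A non-zero map between slope-stable reflexive sheaves of equal slope is an isomorphism. By induction on the length this gives (K1). It also shows that a saturated subsheaf of slope $\mu$ of an object of $\cK_\mu$ lies in $\cK_\mu$, and so is a subbundle.

Let $\cE_t\in\cK_\mu$ and $t_k\to t$, so that $\cE_{t_k}$ is locally free and slope-semistable for large $k$. Let $N_k\subset\cE_{t_k}$ be saturated of slope $\mu$. By (T2) and (T3) a subsequence converges to a subsheaf $N\subset\cE_t$. Its saturation $N'$ is a subbundle in $\cK_\mu$, and $N'/N$ is supported on a set $Y$ of codimension at least two. Outside $Y$ the $N_k$ converge to $N'$ as subbundles.

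Near a point of $Y$ choose a projection $\cE\to\cO^\rho$ that is an isomorphism on $N'$, and a neighborhood $\Delta^{n-2}\times B^2$ such that $\ol\Delta{}^{n-2}\times\partial B^2$ misses $Y$. As $N_k$ is reflexive, the map $N_k\to\cO^\rho$ fails to be an isomorphism along a hypersurface only. For large $k$ this hypersurface misses $\ol\Delta{}^{n-2}\times\partial B^2$, so it is empty. Thus $N_k$ is locally the graph of a holomorphic matrix, and by the maximum principle $N_k\to N'$ as subbundles on all of $X$.

Applied to the steps of Jordan-H\"older filtrations for the slope, this proves (K2). Moreover $\ch(N')=\ch(N_k)=\ch(N)$, so $N=N'$. This proves (K3).
\end{proof}

\section{Deformations of coherent sheaves}

We first recall Kuranishi's construction. Let $(L,D)$ be a differential graded Banach algebra. A \emph{contraction} consists of a bounded projection $H$ onto a space $\cH$ of representatives of the cohomology, with $HD=0$, and a bounded operator $h$ with
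\[Dh+hD=1-H,\qquad h^2=hH=Hh=0.\]
An element $a\in L^1$ is \emph{flat} if $Da+a^2=0$. An invertible $g\in L^0$ acts by $g\cdot a=gag^{-1}-(Dg)g^{-1}$. For small $v\in\cH^1$ let $\alpha(v)$ be the small solution of
\begin{equation}\label{eq:alpha}
\alpha+h(\alpha^2)=v .
\end{equation}

\begin{lemma}\label{le:kur}
For small $a\in L^1$ there is an element $g(a)$, holomorphic in $a$, with $h(g(a)\cdot a)=0$, and $g(a)=1$ if $ha=0$. The small flat elements with $ha=0$ are exactly the $\alpha(v)$ with $H(\alpha(v)^2)=0$. The same holds for holomorphic maps from a complex space to $L^1$.
\end{lemma}

\begin{proof}
Solve for $g=1+u$ with $u\in hL^1$; the linearization in $u$ is $-hDu=-u$. A flat $a$ with $ha=0$ satisfies $a+h(a^2)=Ha$ and $H(a^2)=0$. Conversely, if $H(\alpha^2)=0$, then $\varrho=D\alpha+\alpha^2$ satisfies $\varrho=h(\varrho\alpha-\alpha\varrho)$, so $\varrho=0$.
\end{proof}

Fix an integer $s>n$. In this section and the next, a \emph{form} is a $(0,\bullet)$-form that belongs, together with its $\db$-derivative, to the Sobolev space $H^s_{loc}$. Let $\bE$ be a smooth graded vector bundle of finite rank. A \emph{superconnection} on $\bE$ is an operator of total degree one which is locally $\db$ plus an $\End\bE$-valued form. Gauge transformations are invertible $\End\bE$-valued forms of total degree zero.

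A superconnection $A$ is a \emph{model} if it is locally gauge equivalent to $\db+d$, where $d$ is a holomorphic differential on a trivial graded bundle with cohomology in degree zero only. The cohomology sheaf of $A$ is then a coherent sheaf.

\begin{theorem*}[\cite{bl,bsw}]
Every coherent sheaf on $X$ has a smooth model. The global homomorphism complex of two models computes the Ext-groups of the sheaves.
\end{theorem*}

For a model $A$ let $L$ be the Banach algebra of global $\End\bE$-valued forms, with $D=[A,\cdot\,]$.

\begin{lemma}\label{le:fam}
Let $A$ be a model of $F$, and let $(T,t_0)$ be a germ.
\begin{itemize}
\item[(i)] A flat holomorphic map $a:(T,t_0)\to(L^1,0)$ defines a family of models $A+a$. Its cohomology is a deformation of $F$, compatible with base change.
\item[(ii)] For two such families, with cohomology $\cE$ and $\cE'$, the homomorphism complex over an open set $O\subset X$ has $H^0=\Hom(\cE,\cE')$ and no cohomology in negative degrees. Here germs along $O\times\{t_0\}$ are meant.
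\item[(iii)] Every deformation $\cE$ of $F$ over $(T,t_0)$ arises as in \textup{(i)}.
\end{itemize}
\end{lemma}

\begin{proof}
(i) On a coordinate ball write $A=\db+d$. Rescaling the graded pieces makes $d$ as small as we please. Apply Lemma~\ref{le:kur} to $d+a$ in the algebra of forms on the ball, with $D=\db$, the Bergman projection $H$, and $h=\db^*N$. These operators are bounded in Sobolev norms by Kohn's theorem \cite{fk}. Since $h$ annihilates $0$-forms, $\alpha(v)=v$. So $A+a$ is gauge equivalent, holomorphically in $t$, to $\db+d_T$, with a holomorphic differential $d_T$ that restricts to $d$. Near $t_0$ such a complex has cohomology in degree zero only. This cohomology is flat over $T$ and commutes with base change.

(ii) By the local form just obtained and the Dolbeault lemma, the homomorphism complex is a bounded complex of fine sheaves with cohomology sheaves $\mathcal Ext^j(\cE,\cE')$. These vanish for $j<0$.

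(iii) Locally $d$ is the sum of a free resolution of $F$ and a split exact complex. By flatness the resolution lifts to one of $\cE$. So solutions exist locally on $X$, and it remains to glue.

Let $A_1,A_2$ be solutions on open sets $O_1,O_2$. By (ii) the identity of $\cE$ on $O_1\cap O_2$ is induced by a closed morphism $g$ from $A_1$ to $A_2$. We have $g(t_0)=1+Df$ for some $f$. After subtracting the differential of the constant extension of $f$, we may assume $g(t_0)=1$. Let $\rho_1,\rho_2$ be a partition of unity subordinate to $O_1,O_2$. Then $g_1=1+\rho_2(g-1)$ and $g_2=g_1g^{-1}$ extend by the identity to gauge transformations on $O_1$ and $O_2$. The solutions $g_iA_ig_i^{-1}$ agree on the overlap. Finitely many such steps cover $X$.
\end{proof}

For a smooth model the complex $L$ is elliptic, and Hodge theory provides a contraction. Let $S$ be the subspace $H(\alpha(v)^2)=0$ of a small ball in $\cH^1=\Ext^1(F,F)$. By Lemma~\ref{le:fam} it carries a family $\cF$ with models $A+\alpha(v)$. By Lemma~\ref{le:kur} every small flat element defines a model of a fiber of $\cF$. The two lemmas together show that \emph{$\cF$ is complete at every point $v\in S$}. Indeed a deformation of $\cF_v$ is given by a family of flat elements through $\alpha(v)$, and $g(\alpha(v))=1$.

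\begin{lemma}\label{le:seq}
A set of sheaves is bounded if every sequence in it has a bounded subsequence.
\end{lemma}

\begin{proof}
In the space of flat superconnections on its bundle, each smooth model has a neighborhood whose members define a bounded set of sheaves. There are countably many graded bundles up to isomorphism, and the spaces of superconnections are separable. So countably many of these neighborhoods cover all smooth models. Let $\mathfrak B_j$ be the union of the first $j$ corresponding bounded sets. By Lemma~\ref{le:fam}(iii) the fibers of any family lie locally in some $\mathfrak B_j$. Hence every bounded set lies in some $\mathfrak B_j$. An unbounded set contains sheaves $E_j\notin\mathfrak B_j$, and this sequence has no bounded subsequence.
\end{proof}

\section{Application to deformations of polystable sheaves}

Let $\cK$ be a stability class, and let $E_1,\dots,E_m$ be pairwise non-isomorphic stable objects with smooth models $\bE_i$. The homomorphism complex $L_{ij}$ from $\bE_i$ to $\bE_j$ has no cohomology in negative degrees. Its $H^0$ is $\C$ for $i=j$ and zero otherwise. Choose contractions of the $L_{ij}$ with $\cH^0_{ii}=\C\cdot\mathrm{id}$. These are obtained from the Hodge decomposition by changing the complement of $\im D$ in $\ker D$.

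We consider tuples $W=(W_1,\dots,W_m)$ of hermitian vector spaces, with dimensions between zero and a fixed bound, and set
\begin{gather*}
E_W=\bigoplus W_i\otimes E_i,\qquad G_W=\prod GL(W_i),\\
V_W=\bigoplus\Hom(W_i,W_j)\otimes\cH^1_{ij}.
\end{gather*}
Thus $V_W$ is a space of representations of the Ext-quiver. A morphism from $v\in V_W$ to $v'\in V_{W'}$ is an element $\phi\in\bigoplus\Hom(W_i,W_i')$ with $v'\phi=\phi v$.

We use the model $\bigoplus W_i\otimes\bE_i$ of $E_W$ and the contractions induced by those of the $L_{ij}$. They commute with left and right multiplication by every $\phi\in\bigoplus\Hom(W_i,W_i')$. Solving \eqref{eq:alpha} degree by degree, we see that the homogeneous parts of $\alpha$ satisfy
\begin{equation}\label{eq:nat}
v'\phi=\phi v\quad\Longrightarrow\quad\alpha_l(v')\phi=\phi\,\alpha_l(v).
\end{equation}
Let $U_W\subset V_W$ be the ball of a small radius, the same for all $W$. By \eqref{eq:nat} the series $\alpha=\sum\alpha_l$ converges on $\wt U_W=G_W\cdot U_W$ and is equivariant. We obtain a closed invariant subspace $\wt S_W=\{H(\alpha^2)=0\}\subset\wt U_W$ with an equivariant family $\cF$, which is complete at every point.

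Subrepresentations and quotients of points of $\wt U_W$ again have orbits that meet the balls. By \eqref{eq:nat} they lie in the corresponding spaces $\wt S_{W'}$ whenever the given point lies in $\wt S_W$. Exact sequences of representations then give exact sequences of models, and hence of sheaves.

\begin{theorem}\label{th:local}
If the radius is small enough, the following holds.
\begin{itemize}
\item[(i)] For $v\in\wt S_W$ and $v'\in\wt S_{W'}$, the homomorphisms $\cF_v\to\cF_{v'}$ are exactly the morphisms of representations $v\to v'$. The same is true for germs of holomorphic maps $v,v'$ from a complex space.
\item[(ii)] All $\cF_v$ lie in $\cK$, and $\cF_v$ is stable if and only if $v$ is simple. The sheaf $\gr\cF_v$ is the fiber at the semisimplification of $v$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) After acting by the groups we may assume that $v$ and $v'$ are small. The differential of the homomorphism complex is $D+\delta$, where $\delta\phi=\alpha(v')\phi\mp\phi\,\alpha(v)$ is a small bounded operator. By the perturbation lemma, the map $(1+h\delta)^{-1}$ is a homotopy equivalence from $\cH$, with the differential $H\delta(1+h\delta)^{-1}$, to this complex. Now $\cH^{-1}=0$ and $\cH^0=\bigoplus\Hom(W_i,W_i')$. For $\phi\in\cH^0$ we have
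\[h\delta\phi=(h\alpha(v'))\phi-\phi\,(h\alpha(v))=0,\qquad H\delta\phi=v'\phi-\phi v .\]
The claim follows from Lemma~\ref{le:fam}(ii). The argument is unchanged for holomorphic coefficients.

(ii) The fibers lie in $\cK$ by (K2). In view of the remark on exact sequences, we need only show that a simple $v$ gives a stable sheaf. If this fails for every radius, there are simple $v_k\to0$ in some $\wt S_W$ and non-zero quotients $\cF_{v_k}\to Q_k\in\cK$ of smaller rank. By (K3) we may assume that they converge to a quotient of $E_W$ in $\cK$. This quotient is some $E_{W'}$ with $\dim W'<\dim W$. By completeness $Q_k\simeq\cF_{v_k'}$ with $v_k'\to0$ in $\wt S_{W'}$. By (i) there is a non-zero morphism from the simple representation $v_k$ to a representation of smaller dimension, which is impossible.
\end{proof}

\section{Application to moduli of semistable sheaves}

A complex space $\cM$ \emph{corepresents} $\cK$ if it receives morphisms $\varphi_\cE:T\to\cM$ for all families $\cE$ with fibers in $\cK$, compatible with isomorphisms and base change, and if every such system of morphisms to another complex space factors uniquely through $\cM$.

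\begin{theorem}\label{th:moduli}
Every stability class $\cK$ is corepresented by a Hausdorff complex space $\cM(\cK)$. Its points are the isomorphism classes of polystable objects, and $\varphi_\cE(t)=[\gr\cE_t]$. Near $[E_W]$ it is isomorphic to $\wt S_W\an G_W$. The stable points form the complement of a closed analytic subset.

The reduction of $\coprod_\mu\cM(\cK_\mu)$ is the space $\cM_{GIT}$ of \cite{bs1}.
\end{theorem}

\begin{proof}
Let $\cM$ be the set of isomorphism classes of polystable objects. By Theorem~\ref{th:local} each quotient $C=\wt S_W\an G_W$ maps injectively to $\cM$, by $p(v)\mapsto[\gr\cF_v]$. We regard $C$ as a subset of $\cM$.

Let $\cE$ be a family over $T$ and suppose that $[\gr\cE_t]\in C$. The Rees construction for a Jordan-H\"older filtration gives a family over $\C$ with fiber $\gr\cE_t$ at $0$ and fiber $\cE_t$ elsewhere. By completeness $\cE_t\simeq\cF_v$ for some $v\in\wt S_W$. By completeness at $v$, the family $\cE$ is induced near $t$ by a morphism $\psi$ to $\wt S_W$. Two choices of $\psi$ differ locally by a morphism to $G_W$, by Theorem~\ref{th:local}(i). Hence $T_C=\{t:[\gr\cE_t]\in C\}$ is open, and the maps $p\circ\psi$ glue to a morphism $T_C\to C$. It is compatible with isomorphisms and base change.

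Apply this to the family over a second space $\wt S'$ with quotient $C'$. The resulting morphism is invariant and is defined on the preimage of $C\cap C'$. So $C\cap C'$ is open in $C'$, and its inclusion into $C$ is induced by a canonical morphism. By compatibility with base change these morphisms satisfy the cocycle condition. They make $\cM$ a complex space that receives the morphisms $\varphi_\cE$.

Any other compatible system gives invariant morphisms on the spaces $\wt S_W$. These descend uniquely to the quotients and agree on overlaps. Since every family is locally induced from some $\wt S_W$, this is the universal property.

Write two given polystable objects as $E_W$ and $E_{W'}$, using one list $E_1,\dots,E_m$. If the corresponding charts meet, Theorem~\ref{th:local}(i) gives an isomorphism between representations on $W$ and $W'$. Then $E_W\simeq E_{W'}$. So $\cM$ is Hausdorff. The assertion on stable points follows from Theorem~\ref{th:local}(ii) and Section~\ref{se:git}.

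For $\cK_\mu$ take the bundles $E_i$ as their own models, with the Hodge contractions of their Hermite-Einstein metrics. Then $H(\alpha^2)$ is the obstruction map used in \cite{bs1}, and the reductions of our charts are the local models of $\cM_{GIT}$.
\end{proof}

\section{Limits of Hermite-Einstein connections}\label{se:lim}

Let $n\ge2$. In this section $(E_k)$ is a sequence of slope-stable reflexive sheaves of rank $r$ for which $c_1(E_k)$ and $\ch_2(E_k)\cdot\omega^{n-2}$ are bounded. We shall show that a subsequence is bounded. All assertions concern large $k$, and the index $k$ is often omitted.

\subsection{Uhlenbeck limits}
The singular set $\Sigma_k$ of $E_k$ has codimension at least three. By Bando and Siu \cite{bsi}, $E_k|X\setminus\Sigma_k$ has a Hermite-Einstein connection $\nabla_k$ with square integrable curvature $\Theta_k$. The form $\gamma_k=\tr(\Theta_k\we\Theta_k)$ extends to $X$ as a closed current \cite[\S2.3]{ti}. Since $H^4(X)\to H^4(X\setminus\Sigma_k)$ is injective, it represents a fixed multiple of $\ch_2(E_k)$.

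The usual pointwise identity for $\gamma_k\we\omega^{n-2}$ now bounds $\|\Theta_k\|_{L^2}$, and hence the mass of $\gamma_k$. The classes $\ch_2(E_k)$ lie in a lattice. After passing to a subsequence, the $\gamma_k$ therefore converge as currents and have the same harmonic part $\gamma^0$.

The monotonicity formula and the $\eps$-regularity theorem hold for these singular connections, and they give the following form of Uhlenbeck's theorem (\cite{ti,tt}; cf.\ \cite[\S2]{cs}).

\begin{theorem*}
After passing to a subsequence there are a closed set $Z\subset X$ of finite $(2n-4)$-dimensional Hausdorff measure and a hermitian holomorphic bundle $E_\infty$ on $X\setminus Z$ with the following property. Each compact subset of $X\setminus Z$ misses $\Sigma_k$ for large $k$, and, under unitary identifications on an exhaustion of $X\setminus Z$, the $\nabla_k$ converge in $C^\infty_{loc}$ to the Chern connection of $E_\infty$.
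\end{theorem*}

Let $\eta_k$ be the result of applying the Green operator and then $\db^*$ to $\gamma_k$. Then
\[\db\eta_k=\gamma_k-\gamma^0 .\]
By elliptic regularity the $(2,1)$-form $\eta_k$ is smooth off $\Sigma_k$, and the sequence converges in $C^\infty_{loc}(X\setminus Z)$.

We shall use two slicing facts \cite{sh}. Let $Y\subset\C^N$ be locally closed. If its $(2N-2)$-dimensional measure vanishes, almost every complex line through a given point meets $Y$ at most in that point. If its $(2N-1)$-dimensional measure vanishes, then on almost every such line almost every circle around the point misses $Y$.

\subsection{Analytic sequences and framings}
Let $b=(b_k)$ be a sequence in a Banach space, converging to $b_\infty$. A sequence $y_k$ in another Banach space is \emph{$b$-analytic} if $y_k=\Phi(b_k)$ for large $k$, with $\Phi$ holomorphic near $b_\infty$. A sequence of smooth functions or forms is $b$-analytic near a point if it is so in every $C^l$-norm on some neighborhood. We say \emph{analytic} when $b$ is understood.

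Analytic sequences converge. They can be patched by partitions of unity. They are preserved by algebraic operations, by differentiation, and by inversion if the limit is invertible. For holomorphic functions it suffices to check the $L^2$-norm, and $\Phi$ can be taken with holomorphic values; both follow by composing with a Bergman projection. A \emph{disc} will be a closed round disc in an affine line of a coordinate chart.

\begin{lemma}\label{le:cauchy}
Let $f_k$ be smooth on a fixed neighborhood of a disc. If $\db f_k$ is analytic near the disc and $f_k$ is analytic near its boundary, then $f_k$ is analytic near the disc.
\end{lemma}

\begin{proof}
Apply the Cauchy-Pompeiu formula to $\rho f_k$ on the nearby parallel discs, where $\rho$ is a cut-off function that is non-constant only near the boundary.
\end{proof}

A holomorphic frame $e$ of $E_k$ defines a flat connection $d_e$. The difference $\theta_e=\nabla_k-d_e$ is an $\End E_k$-valued $(1,0)$-form with $\db\theta_e=\Theta_k$.

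\begin{definition}
A \emph{framing} on an open subset of $X\setminus Z$ is a sequence $\eps=(e_k,\xi_k)$ of holomorphic frames $e_k$ of $E_k$ and smooth $(2,0)$-forms $\xi_k$ such that $e_k$ converges in $C^\infty_{loc}$ to a frame of $E_\infty$, the $\xi_k$ converge in $C^\infty_{loc}$, and
\begin{equation}\label{eq:lambda}
\lambda_\eps=\db\xi_k-\eta_k+\tr(\theta_{e_k}\we\Theta_k)
\end{equation}
is independent of $k$. On each compact subset the terms need only be defined for large $k$.
\end{definition}

Note that $\db\lambda_\eps=\gamma^0$, and that $\lambda_\eps$ is determined by the limit of $\eps$. The \emph{transition} between two framings is
\[[\eps:\eps']=(g,c)=\bigl(e^{-1}e',\ \xi-\xi'-\tr(\theta_e\we\theta_{e'})\bigr).\]
From $\db\tr(\theta_e\we\theta_{e'})=\tr(\theta_{e'}\we\Theta)-\tr(\theta_e\we\Theta)$ we get
\begin{equation}\label{eq:dbc}
\db c=\lambda_\eps-\lambda_{\eps'} .
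\end{equation}
Since $\theta_e-\theta_{e'}=d_{e'}-d_e$, we have $[\eps:\eps'']=[\eps:\eps']*[\eps':\eps'']$ for the Chern-Simons group law
\begin{equation}\label{eq:law}
(g,c)*(g',c')=\bigl(gg',\ c+c'+\tr(g^{-1}dg\we dg'\,g'^{-1})\bigr).
\end{equation}
The connections $\nabla_k$ do not occur in this law.

A \emph{$b$-atlas} on an open set is a covering by framings with $b$-analytic transitions. A framing, or a convergent sequence of frames, is \emph{compatible} if its transitions to the atlas are analytic.

\begin{lemma}\label{le:stein}
Let $Y\subset X\setminus Z$ be a compact product of discs, circles and points in a coordinate chart, and let a $b$-atlas near $Y$ be given. Every frame $e_\infty$ of $E_\infty$ near $Y$ is the limit of compatible frames $e_k$ near $Y$. Any such frames can be completed to a compatible framing with a prescribed limit $\xi_\infty$. If no atlas is given, the same holds without the word compatible.
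\end{lemma}

\begin{proof}
On a small pseudoconvex neighborhood of $Y$ let $\mathsf T=\db^*N$. This operator is bounded in $L^2$, preserves interior regularity, and satisfies $\db\mathsf T+\mathsf T\db=1$ in positive degrees. Let $(e_i,\xi_i)$ be framings of the atlas, with a subordinate partition of unity $\rho_i$.

The smooth frames $f_k=\sum\rho_i\,e_{i,k}\,e_{i,\infty}^{-1}e_\infty$ converge to $e_\infty$. The matrices $a_k=f_k^{-1}\db f_k$ are analytic and tend to zero. Solve $u=1-\mathsf T(a_ku)$ in $L^2$; the solution is holomorphic in $a_k$. As $\db a_k+a_k\we a_k=0$, the form $\varrho=\db u+a_ku$ satisfies $\varrho=-\mathsf T(a_k\we\varrho)$, and so it vanishes. Thus $e_k=f_ku$ is holomorphic, compatible, and tends to $e_\infty$.

Put $\xi^{(i)}=\xi_i+\tr(\theta_e\we\theta_{e_i})$. The pairs $(e,\xi^{(i)})$ are compatible framings, so the differences $\xi^{(i)}-\xi^{(j)}$ are analytic. Hence for $\xi'=\sum\rho_i\xi^{(i)}$ the right-hand side of \eqref{eq:lambda} is an analytic sequence $\lambda_k'$, with $\db\lambda'_k=\gamma^0$. Take
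\[\xi_k=\xi_k'-\mathsf T(\lambda_k'-\lambda_\infty')+\xi_\infty-\xi_\infty' .\]
Without an atlas, start from $f_k=e_\infty$ and $\xi'=0$.
\end{proof}

\subsection{Jumping divisors}\label{se:jump}
Let $(t,z,w)\in\C^{n-2}\times\C\times\C$ be coordinates near a closed unit polydisc $\ol U\subset X$. Put
\[\pi(t,z,w)=(t,z),\qquad A_z=\ol U\cap\{|z|=1\},\qquad A_w=\ol U\cap\{|w|=1\}.\]
A frame $\tau$ near $A_w$ extends a sheaf to $\ol\Delta{}^{n-1}\times\PP^1$: glue it to the trivial bundle with frame $\tau$ on $|w|\ge1$. The extension is denoted by a tilde.

\begin{definition}
A \emph{box} is such a polydisc $U$, with $A_z\cup A_w$ disjoint from $Z$, together with a frame $\tau_\infty$ of $E_\infty$ near $A_w$ for which $\wt E_\infty$ is trivial on the lines $\{(t,z)\}\times\PP^1$ with $|z|=1$.
\end{definition}

Over $|z|=1$ the bundle $\wt E_\infty$ has a unique frame $\sigma_\infty$ that equals $\tau_\infty$ at $w=\infty$. For each box we fix a form $\lambda$ near $\ol U$ with $\db\lambda=\gamma^0$. We also fix $(2,0)$-forms near $A_w$ and $A_z$ that solve the limit of \eqref{eq:lambda} for this $\lambda$ and the frames $\tau_\infty$ and $\sigma_\infty$.

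Suppose that a $b$-atlas is given near $A_z\cup A_w$. By Lemma~\ref{le:stein} there is a compatible framing $\wh\tau=(\tau,\xi^\tau)$ near $A_w$ with the fixed limit. It defines $\wt E_k$. There are also compatible frames $e_k\to\sigma_\infty$ near $A_z$. Put $M=\tau_\infty^{-1}\sigma_\infty$ and factor
\[M^{-1}\tau_k^{-1}e_k=m_-m_+^{-1},\]
with $m_+$ holomorphic for $|w|\le1$, with $m_-$ holomorphic for $|w|\ge1$, and $m_-(\infty)=1$. Near the identity this factorization exists and is holomorphic, by the implicit function theorem in the Wiener algebra. So $\sigma_k=e_km_+$ is compatible. It is the frame of $\wt E_k$ over $|z|=1$ that equals $\tau_k$ at infinity. Complete it to a compatible framing $\wh\sigma{}^0=(\sigma,\xi^0)$ near $A_z$ with the fixed limit.

The set $\pi(\Sigma_k)$ has codimension at least two. Outside it, $R\pi_*\wt E_k(-1)$ is locally represented by a square matrix. Its determinant defines the divisor $D_k$ of jumping lines, which extends across $\pi(\Sigma_k)$. As $D_k$ misses $|z|=1$, it is the divisor of a polynomial $P_k(t,z)$ that is monic in $z$.

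\begin{lemma}\label{le:power}
Let $c_k$ be the second component of $[\wh\sigma{}^0:\wh\tau]$, and let $z_j(t)$ be the roots of $P_k(t,\cdot)$. There is a universal constant $C_0\ne0$ such that
\[\int_{\{t\}\times\{|z|=|w|=1\}}z^l\,c_k=C_0\sum_jz_j(t)^l\qquad(l\ge0).\]
In particular $P_k$ is $b$-analytic, and its limit $P_\infty$ depends only on the box.
\end{lemma}

\begin{proof}
By continuity we may assume that the bidisc $B=\{t\}\times\ol\Delta{}^2$ misses $\Sigma_k$. Restrict everything to $B$ and put $\beta=\eta_k+\lambda$. Then
\begin{equation}\label{eq:rel}
\db\beta=\tr(\Theta\we\Theta),\qquad\db\xi=\beta-\tr(\theta_e\we\Theta)
\end{equation}
for both framings $(e,\xi)$. Replace $\nabla$ by $\nabla+\vartheta$, where $\vartheta$ is any $\End E_k$-valued $(1,0)$-form on $B$, and $\Theta$ by $\Theta'=\Theta+\db\vartheta$. Replace $\beta$ by $\beta+\tr(\vartheta\we(\Theta+\Theta'))$ and $\xi$ by $\xi+\tr(\theta_e\we\vartheta)$. Then \eqref{eq:rel} persists, and $c_k$ does not change.

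We may therefore assume that $\nabla$ is the Chern connection of a metric on $\wt E_k|\ol\Delta\times\PP^1$ for which $\sigma$ is unitary near $|z|=1$. There $\theta_\sigma=0$ and $\Theta=0$, so $\db\xi^0=\beta$ and $c_k=\xi^0-\xi^\tau$. Let $\partial_w$ be the face $|w|=1$ of $\partial B$. On a surface $d=\db$ on $(2,q)$-forms. Stokes' theorem, applied to $B$ and then to its two faces, gives
\[\int_Bz^l\tr(\Theta\we\Theta)=\int_{|z|=|w|=1}z^lc_k+\int_{\partial_w}z^l\tr(\theta_\tau\we\Theta),\]
with a suitable orientation of the torus. On $|w|\ge1$ we have $\tr(\Theta\we\Theta)=\db\tr(\theta_\tau\we\Theta)$. So the integral over this part is the negative of the last term, and
\[\int_{|z|=|w|=1}z^lc_k=\int_{\Delta\times\PP^1}z^l\tr(\Theta\we\Theta).\]

The determinant of the cohomology of $\wt E_k(-1)$ has a canonical section with divisor $\sum[z_j(t)]$. Give it the Quillen metric for the Fubini-Study metrics. The norm of the section is constant near $|z|=1$, where the hermitian bundle is a product. We have $\ch(\cO(-1))\td(\PP^1)=1$ as forms. By the theorem of Bismut, Gillet and Soul\'e \cite{bgs}, the curvature is thus a non-zero universal multiple of $\pi_*\tr(\Theta\we\Theta)$. Integrating the Poincar\'e-Lelong formula against the harmonic function $z^l$ proves the identity.

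The case $l=0$ shows that $\deg P_k$ is eventually constant. The remaining assertions follow from Newton's formulas.
\end{proof}

Outside $\pi(\Sigma_k)$, restriction to $w=\infty$ gives an exact sequence
\[0\to\pi_*\wt E_k\to\cO^r\to R^1\pi_*\wt E_k(-1),\]
and $P_k$ annihilates the last term. By reflexivity $P\sigma$ extends holomorphically to a neighborhood of $\ol U$, and $\sigma$ is a frame wherever $P\ne0$. The line bundle $\det\wt E_k$ is trivial on all lines, so $\det\sigma$ has neither zeros nor poles. Hence $P^r\sigma^{-1}$ is holomorphic too.

Put $m=r+2$. The form $P^m(\eta_k+\lambda-\tr(\theta_\sigma\we\Theta_k))$ is smooth and $\db$-closed on a slightly larger polydisc with $\Sigma_k$ removed. By Scheja's theorem \cite{sc} this set has $H^1(\cO)=0$, so the form equals $\db\zeta_k$ for a smooth $\zeta_k$. We set
\[\wh\sigma=(\sigma,\ P^{-m}\zeta).\]
Where $P_k\ne0$ this pair satisfies \eqref{eq:lambda} with the fixed $\lambda$.

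For a framing $\eps=(e,\xi)$ let $c$ be the second component of $[\eps:\wh\sigma]$, and put
\[R(\eps)=\bigl(e^{-1}P\sigma,\ P^r\sigma^{-1}e,\ P^mc\bigr).\]
These sequences extend smoothly across $D_k$. The first two are holomorphic, and the third has the analytic derivative $P^m(\lambda_\eps-\lambda)$. By \eqref{eq:law}, whether $R(\eps)$ is analytic near a point does not depend on the choice of a compatible $\eps$.

The third component $R_3(\wh\tau)$ is holomorphic near $A_w$. We normalize $\zeta$, by adding a holomorphic form, so that the Laurent series of $R_3(\wh\tau)$ contains only negative powers of $w$.

\begin{lemma}\label{le:box}
The sequence $R(\eps)$ converges on $U\setminus Z$ for every framing $\eps$. For each compact $K_1\subset U\setminus Z$ there is a compact $K\subset X\setminus Z$, independent of $b$ and of the atlas, with the following property. If the atlas is defined near $K$, then $R(\eps)$ is analytic near $K_1$ for compatible $\eps$.
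\end{lemma}

\begin{proof}
Near $A_z\cap A_w$ the first two components of $R(\wh\tau)$ are analytic. So is $R_3(\wh\tau)-R_3(\wh\sigma{}^0)$, since it is $P^m$ times the second component of $[\wh\tau:\wh\sigma{}^0]$. The form $R_3(\wh\sigma{}^0)$ is holomorphic for $|w|\le1$. Hence $R_3(\wh\tau)$ is the negative part of the Laurent series of this difference, and it is analytic as well. Lemma~\ref{le:cauchy}, applied to the $z$-discs, shows that $R(\wh\tau)$ is analytic near $A_w$.

By Lemmas~\ref{le:stein} and \ref{le:cauchy}, the analyticity of $R$ propagates from the boundary of a disc to the disc, provided that the disc lies in $\ol U$ and in the domain of the atlas.

Let $y\in U\setminus Z$. The set $\pi(Z\cap\ol U)$ has $(2n-3)$-dimensional measure zero. So there is a small disc in $U\setminus Z$, centered at $y$ and with $w$ constant, whose boundary projects to the complement of that set. The $w$-discs through its boundary points miss $Z$ and have their boundaries in $A_w$. Thus $y$ is reached from $A_w$ in two steps. Small translates of these discs serve for all points near $y$. Let $K$ contain $A_z\cup A_w$ and the discs needed for a finite covering of $K_1$.

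The same argument, with convergent sequences in place of analytic ones and with arbitrary framings, proves the first assertion.
\end{proof}

In particular $\wh\sigma$ is a framing on $U\setminus(Z\cup\{P_\infty=0\})$. The construction can also be performed without an atlas. It then yields convergent sequences with the same $P_\infty$.

\subsection{Extension of an atlas}
\begin{lemma}\label{le:cover}
There are finitely many boxes $U_a$ and open sets $U_a'\Subset U_a$ with the following property. Each point of $X$ has a neighborhood $N$ and a non-empty set $I$ of indices such that $N\subset U_a'$ for $a\in I$, and the common zeros in $N$ of the $P_{a,\infty}$, $a\in I$, lie in $Z$.
\end{lemma}

\begin{proof}
We first find a box centered at a given point $x$. Choose the $w$-axis so that it meets $Z$ at most in $x$. For a small base polydisc, $A_w$ misses $Z$. By the Oka-Grauert principle $E_\infty$ has a frame $\tau_\infty$ near $A_w$. Multiplying it by a matrix function of $w$, we can make $\wt E_\infty$ trivial on one line that misses $Z$.

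The complement of $\pi(Z\cap\ol U)$ in the base is connected, so the jumping lines form a proper analytic subset of it. The union of this subset with $\pi(Z\cap\ol U)$ is closed and has $(2n-3)$-dimensional measure zero. Choose the $z$-axis and a circle on it that misses this union, shrink the $t$-polydisc, and rescale. This gives a box $U$.

Let $y\in\frac12U\setminus Z$. After an arbitrarily small linear change of coordinates, the $w$-disc through $y$ misses $Z$. The bundle $\wt E_\infty$ has degree zero on the corresponding line. Among clutching functions of degree zero, those that give the trivial bundle are dense \cite[Ch.~8]{ps}. So a small change of $\tau_\infty$ makes $\wt E_\infty$ trivial on this line. The conditions defining a box are open, so we obtain a new box, which contains $\frac34U$. For large $k$ the sheaf $\wt E_k$ is trivial on all lines in a fixed neighborhood of that line. By Hurwitz' theorem the new polynomial $P_\infty$ does not vanish at $y$.

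The common zeros in $\frac12U$ of all these polynomials thus lie in $Z$. On the compact set $\frac14\ol U$ finitely many of them have the same common zeros. Take $U_a'=\frac13U$ for the corresponding boxes, and cover $X$ by finitely many sets $\frac14U$.
\end{proof}

\begin{proposition}\label{pr:ext}
There is a compact set $K\subset X\setminus Z$ such that, for every $b$ and every $b$-atlas near $K$, the following holds. The sequences $P_a$ are $b$-analytic, and the holomorphic matrices
\[G_{aa'}=P_a^rP_{a'}\,\sigma_a^{-1}\sigma_{a'}\]
are $b$-analytic near the closure of $U_a'\cap U_{a'}'$. The framings $\wh\sigma_a$, restricted to $U_a'\setminus(Z\cup\{P_{a,\infty}=0\})$, form a $b$-atlas on all of $X\setminus Z$.
\end{proposition}

\begin{proof}
Let $C_{aa'}$ be $(P_aP_{a'})^m$ times the second component of $[\wh\sigma_a:\wh\sigma_{a'}]$. It is smooth on $(U_a\cap U_{a'})\setminus\Sigma_k$, and
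\[\db C_{aa'}=(P_aP_{a'})^m(\lambda_a-\lambda_{a'}).\]
After subtracting a local solution of this equation, Hartogs' theorem shows that $C_{aa'}$ extends smoothly across $\Sigma_k$. By \eqref{eq:law}, both $G_{aa'}$ and $C_{aa'}$ are analytic wherever $R_a(\eps)$ and $R_{a'}(\eps)$ are analytic for one framing $\eps$.

Cover the closure of $U_a'\cap U_{a'}'$ by finitely many polydiscs $\Delta^{n-1}\times\Delta\Subset U_a\cap U_{a'}$ for which $\ol\Delta{}^{n-1}\times\partial\Delta$ misses $Z$. Apply Lemma~\ref{le:box}, for both boxes, to the union $K_1$ of these boundary parts. Let $K$ be the union of the resulting compact sets over all pairs $a,a'$. By Lemma~\ref{le:cauchy}, $G_{aa'}$ and $C_{aa'}$ are analytic on the polydiscs. Division by powers of $P_a$ and $P_{a'}$ shows that the transitions are analytic. The domains cover $X\setminus Z$ by Lemma~\ref{le:cover}.
\end{proof}

\subsection{Reduction to finite dimension}
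Enlarge $K$ so that it contains neighborhoods of the sets $A_w$ of all boxes $U_a$.

\begin{proposition}\label{pr:finite}
There are a sequence $y=(y_k)$ tending to $0$ in some $\C^N$ and a $y$-atlas near $K$.
\end{proposition}

\begin{proof}
By slightly tilting a $w$-disc of a box, we see that each point of $K$ is an interior point of a disc in $X\setminus Z$ whose boundary lies in the interior of $K$. Thicken these discs. We obtain finitely many coordinate polydiscs $O_i=\Delta^{n-1}\times\Delta\Subset X\setminus Z$ that cover $K$ and whose rims $\Delta^{n-1}\times\{1-\rho<|w|<1\}$ lie in $K$, for some $\rho>0$. By Lemma~\ref{le:stein} there are framings $\eps_i^0$ near $\ol O_i$. Let $x^0_k$ be the collection of their transitions, with limit $x_\infty$.

\smallskip
\emph{Step 1: a slice for the changes of framing.}
For an open set $O$, let $H^s(O)$ be the space of restrictions of elements of $H^s(X)$, with the quotient norm. Since $s>n$, it is a Hilbert space and an algebra. Let $\cC$ be the Hilbert space of collections $(g_{ij},c_{ij})$ of matrices of class $H^{s+1}$ and $(2,0)$-forms of class $H^s$ on the sets $O_i\cap O_j$. Let $\Gamma$ be the space of collections $\bu=(u_i,v_i)$ of \emph{holomorphic} matrices and $2$-forms of these classes on the sets $O_i$. The action
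\[(\bu\cdot x)_{ij}=\bu_i^{-1}*x_{ij}*\bu_j\]
is holomorphic near $(\mathbf1,x_\infty)$, where $\mathbf 1$ is the unit. Let $\delta:\Gamma\to\cC$ be its derivative in $\bu$ at this point. The first component of $\delta\bu$ is $g_{ij,\infty}u_j-u_ig_{ij,\infty}$. The second is $v_j-v_i$, plus terms of order at most one in $u_i$ and $u_j$. We claim that
\begin{equation}\label{eq:est}
\|\bu\|_\Gamma\le C\bigl(\|\delta\bu\|_\cC+\|\bu\|_{L^2}\bigr).
\end{equation}
By subharmonicity along the $w$-discs, the Sobolev norms of a holomorphic function on $O_i$ are bounded by those on the rim. The rim is covered by relatively compact subsets of the $O_j$. On these $u_i$ is expressed by $\delta\bu$ and $u_j$, and all derivatives of $u_j$ are bounded by $\|u_j\|_{L^2(O_j)}$. This estimates the $u_i$. The same argument then estimates the $v_i$, and \eqref{eq:est} follows.

By Rellich's lemma, $\delta$ has closed range and a kernel $\mathcal N$ of finite dimension. By the implicit function theorem, for $x$ near $x_\infty$ and small $\nu\in\mathcal N$ there is a unique $\bu=\Psi(x,\nu)$ near $\mathbf1$ such that
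\[\bu\cdot x-x_\infty\perp\im\delta,\qquad \mathrm{pr}_{\mathcal N}(\bu-\mathbf1)=\nu ,\]
and $\Psi$ is holomorphic. Put $\bu_k=\Psi(x_k^0,0)$. Define framings $\eps_i$ on $O_i$ by $[\eps_i^0:\eps_i]=\bu_i$. Their transitions $x_k=\bu_k\cdot x^0_k$ satisfy $x_k-x_\infty\perp\im\delta$.

\smallskip
\emph{Step 2: a fixed point equation.}
Let $\iota$ be the inclusion of $\cC$ into the corresponding $L^2$-space. It is a compact operator. Put $b_k=\iota x_k$. By \eqref{eq:dbc} the differences $x_k-x_\infty$ are holomorphic, so the $\eps_i$ form a $b$-atlas near $K$. Proposition~\ref{pr:ext} provides a $b$-atlas on all of $X\setminus Z$. Apply Lemma~\ref{le:stein} to this new atlas. We obtain framings $\eps_i'$ on neighborhoods of the closed polydiscs $\ol O_i$, with the same limits as the $\eps_i^0$, whose transitions $x_k'$ are $b$-analytic \emph{as a sequence in $\cC$}.

The transitions $\bu_i'=[\eps_i':\eps_i]=[\eps_i':\eps_i^0]*\bu_i$ are holomorphic by \eqref{eq:dbc}, and they tend to $\mathbf1$ in $\Gamma$. They satisfy $x_k=\bu_k'\cdot x_k'$. By uniqueness $\bu_k'=\Psi(x_k',\nu_k)$ with $\nu_k\to0$ in $\mathcal N$. Hence $x_k=\Phi(b_k,\nu_k)$ for a holomorphic map $\Phi$ with values in $\cC$, and
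\[b_k=\iota\,\Phi(b_k,\nu_k).\]
The derivative of $(b,\nu)\mapsto b-\iota\Phi(b,\nu)$ is a Fredholm operator. By the implicit function theorem its zeros near $(b_\infty,0)$ lie on a submanifold of finite dimension. Let $y_k$ be the coordinates of $(b_k,\nu_k)$ on this submanifold. Then $b$ is $y$-analytic, and the $\eps_i$ form a $y$-atlas.
\end{proof}

\begin{theorem}\label{th:refl}
The slope-stable reflexive sheaves with given bounds for the rank, for $c_1$ and for $\ch_2\cdot\,\omega^{n-2}$ form a bounded set.
\end{theorem}

\begin{proof}
By Lemma~\ref{le:seq} it suffices to treat the subsequence $(E_k)$ considered above. By Propositions~\ref{pr:ext} and \ref{pr:finite} there are holomorphic functions $P_a(x,y)$ and matrices $G_{aa'}(x,y)$, defined for $x$ in $U_a'$ and $U_a'\cap U_{a'}'$ respectively and for small $y\in\C^N$, whose values at $y_k$ are the given sequences. Put $g_{aa'}=G_{aa'}/(P_a^rP_{a'})$.

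The identities $g_{aa}=1$ and $g_{aa'}g_{a'a''}=g_{aa''}$ define an analytic set of parameters that contains the $y_k$. Let $S$ be its normalization. The $y_k$ lift to a relatively compact sequence in $S$, which we denote by the same letters. The cocycle defines a vector bundle $\mathcal V$ on the open set $\bigcup_a\{P_a\ne0\}\subset X\times S$, with frames $\sigma_a$.

Let $N$ and $I$ be as in Lemma~\ref{le:cover}, and let $Y\subset N\times S$ be the common zero set of the $P_a$ for $a\in I$. Its fiber at $y=0$ is an analytic subset of $Z$, so it has codimension at least two. After shrinking $N$ and $S$ this holds for all fibers. The columns of the $P_a\sigma_a$, $a\in I$, are holomorphic sections of $\mathcal V$ that generate it outside $Y$. Written in one frame $\sigma_{a_0}$, they generate a coherent subsheaf of $P_{a_0}^{-r}\cO^r$ on $N\times S$. Its reflexive hull is the unique reflexive extension of $\mathcal V$ across $Y$.

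These extensions glue to a coherent sheaf $\cE$ on $X\times S$. Its fiber at $y_k$ agrees with $E_k$ in codimension one, so $E_k\simeq(\cE_{y_k})^{**}$. Hence the sequence is bounded.
\end{proof}

\section{Boundedness and compactness}

The passage from reflexive to torsion-free sheaves follows the usual lines; for surfaces compare \cite{zh}.

\begin{theorem}\label{th:bounded}
On a compact K\"ahler manifold, the slope-semistable torsion-free sheaves with a given Chern character form a bounded set.
\end{theorem}

\begin{proof}
For curves this is classical, so let $n\ge2$. Such a sheaf $E$, of rank $r$, has a filtration with torsion-free slope-stable factors $E_i$ of slope $\mu(E)$ and ranks $r_i$. Put $F_i=E_i^{**}$ and $Q_i=F_i/E_i$. Let $[Q_i]$ be the effective cycle of $Q_i$ in codimension two. The classes $\beta_i=c_1(F_i)/r_i-c_1(E)/r$ are primitive. With $\Delta(F)=c_1(F)^2/\rk F-2\ch_2(F)$ we have
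\[\Delta(E)=\sum\Delta(F_i)-\sum r_i\beta_i^2+2\sum[Q_i].\]
Multiply by $\omega^{n-2}$. The terms $\Delta(F_i)\cdot\omega^{n-2}$ are non-negative by Bogomolov's inequality \cite{bsi}. The form $-\beta^2\cdot\omega^{n-2}$ is positive definite on primitive real $(1,1)$-classes, and $[Q_i]\cdot\omega^{n-2}\ge0$. So $c_1(F_i)$ and $\ch_2(F_i)\cdot\omega^{n-2}$ are bounded in terms of $\ch(E)$. By Theorem~\ref{th:refl} the $F_i$ form a bounded set.

The sheaf $\bigoplus Q_i$ is a quotient of $\bigoplus F_i$, and its Chern character $\sum\ch(F_i)-\ch(E)$ takes finitely many values. By (T2) these quotients form a bounded set. By (T1) so do the kernels $\bigoplus E_i$, their direct summands $E_i$, and finally the iterated extensions $E$.
\end{proof}

\begin{theorem}\label{th:main}
Let $(X,\omega)$ be a connected compact K\"ahler manifold, and let $\kappa\in H^*(X,\mathbb Q)$ be a class of positive rank. The Gieseker-Maruyama semistable sheaves with Chern character $\kappa$ are corepresented by a compact Hausdorff complex space $\cM(\kappa)$.

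Its points are the isomorphism classes of polystable sheaves. Near $[E]$ it is the analytic GIT-quotient of a Kuranishi space of $E$ by $\mathrm{Aut}(E)$. It contains the moduli space of slope-stable vector bundles with Chern character $\kappa$ as an open subspace.
\end{theorem}

\begin{proof}
Let $q$ be the Hilbert polynomial of $\kappa$ divided by its rank. The Chern character is locally constant in families, so $\kappa$ defines an open and closed subspace $\cM(\kappa)$ of $\cM(\cK_q)$. Slope-stability and local freeness are open conditions \cite{t3}. By Proposition~\ref{pr:classes} and Theorem~\ref{th:moduli}, only compactness remains to be shown.

By Theorem~\ref{th:bounded} all semistable sheaves of class $\kappa$ occur in one family over a manifold $S$, at points of a compact set $K$. We keep only the finitely many components of $S$ that meet $K$ and carry such a sheaf. By (T4) their general fibers are semistable. Apply (T5) to each of them. We obtain a family $\cE'$ that is semistable of class $\kappa$ near the compact preimage $K'$ of $K$, and all the given sheaves still occur over $K'$. Therefore $\cM(\kappa)=\varphi_{\cE'}(K')$ is compact.
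\end{proof}

\end{document}
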